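\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exms}[theorem]{Examples}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\dfn}[1]{\textsl{#1}}
\newcommand{\start}[1]{\bigskip\noindent{\bfseries\itshape #1}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Tset}{\mathbf{T}_{\mathrm{set}}}
\newcommand{\Tun}{\mathbf{T}_{\mathrm{univ}}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Zer}{\mathrm{Z}}
\newcommand{\IZR}{\mathrm{IZF}_{R}}
\newcommand{\IZU}{\mathrm{IZF}_{R}^{U}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\Rf}{\mathrm{R}}
\newcommand{\Hy}{\mathrm{H}}
\newcommand{\De}{\mathrm{D}}
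\newcommand{\Sy}{\mathrm{S}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\nn}{^{\neg\neg}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\ec}{\exists^{c}}
\newcommand{\eps}{\mathrel{\varepsilon}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\num}[1]{\underline{#1}}

\begin{document}

\title[Descent beyond quotient completion]{Descent beyond quotient completion:
univalence is not conservative over impredicative type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that univalence proves sentences of second order arithmetic which are
not provable in impredicative type theory with quotients, extensionality, unique
choice and infinitely many universes. The negative translation of Borel
determinacy is one of them. Over a single $\Sigma^1_2$ hypothesis the difference
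becomes one of consistency strength. The main tool is a modified realizability
model of intuitionistic set theory with Replacement, whose potential realizers
are governed by a countable model of set theory. It also yields a relative form
of a conjecture of Friedman and \v{S}\v{c}edrov.
\end{abstract}

\maketitle

\section{Introduction}

Principles of extensionality are commonly regarded as a convenience. They should
make mathematics easier to write without changing what can be proved about
numbers and sets of numbers. A quotient completion supports this opinion, since
it rebuilds an extensional theory inside an intensional one. This paper shows
that, in impredicative type theory, the opinion is wrong for the univalence
axiom.

We begin with the foundational problem, go on to the results, and end with the
origin of the methods.

\paragraph*{The reach of quotient completion in constructive foundations}
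Maietti and Sambin \cite{MS} ask that a constructive foundation have an
intensional level for programs and an extensional level for mathematics, and
Maietti \cite{M09} gives such a system. Maietti and Rosolini \cite{MR} identify
the link between the levels as the elementary quotient completion of a doctrine.
The quotients it adds are of effective descent: a predicate that respects an
equivalence relation comes from a predicate on the quotient. Much can be obtained
in this way at no cost. For instance, Maietti and Sabelli \cite{MSab} prove that
the Calculus of Constructions with basic inductive types is equiconsistent with
its extensional and its classical versions.

Univalent foundations \cite{HoTT} ask for more. Isomorphic sets are equal there,
so that \emph{families of sets} descend as well as predicates. One would like to
know whether this too can be explained away by a model built over a more modest
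type theory. In the predicative case the evidence is favourable: the cubical
model \cite{CCHM} is constructive, and Rathjen \cite{Rat} deduces that univalence
adds no proof-theoretic strength. But univalent mathematics is often developed
impredicatively, with a small type of all propositions. For that case no
reduction has been found, and Uemura \cite{Uem} shows that cubical models may
fail to have such a type.

We prove that there is no reduction which leaves the numbers and the
$\neg\neg$-stable sets of numbers unchanged. We compare two extensions of one
impredicative type theory with quotients, unique choice and infinitely many
universes: $\Tset$ adds uniqueness of identity proofs, and $\Tun$ adds
univalence. Let $\varphi\nn$ be the negative translation of a sentence $\varphi$
of second order arithmetic. Then $\Tun$ proves $\varphi\nn$ whenever $\ZF$ proves
$\varphi$, while $\Tset$ proves $\varphi\nn$ only if $\varphi$ is a theorem of
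Zermelo set theory extended by one axiom. As a consequence:
\begin{itemize}
\item the translation of Borel determinacy is provable in $\Tun$ and not in
$\Tset$;
\item if $\Hy$ says that $\ZFC$ with infinitely many inaccessible cardinals has a
countable well-founded model, then $\Tun+\Hy\nn$ proves the consistency of
$\Tset+\Hy\nn$.
\end{itemize}
This is theorem~\ref{main}. The unprovability statement assumes that $\ZF+\Hy$ is
consistent.

The upper bound holds for intuitionistic set theory with Replacement, $\IZR$,
even with Grothendieck universes. Friedman \cite{Fr73} interpreted $\ZF$ in the
variant of that theory with Collection. Friedman and \v{S}\v{c}edrov \cite{FS}
used Kripke models to show that Replacement does not imply Collection. They also
report that the two theories differ in their provably recursive functions, and
they conjecture that $\ZF$ proves the consistency of $\IZR$. We do not settle the
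conjecture, but we prove it with a $\Sigma^1_2$ hypothesis added on both sides.

The lower bound is a direct version of known ideas: sets as pointed graphs, as in
Miquel \cite{Miq}, and double negation sheaves in univalent type theory, as in
\cite{QT,RSS}. The new work is in the upper bound. A finite Kripke model cannot
give it, because negative sentences are decided at the terminal nodes, and these
are models of $\ZF$. We keep a strong model of set theory at a second node, in
the spirit of \cite{FS}, but we use it only to say which numbers are
\emph{potential} realizers, in the sense of Kreisel's modified realizability as
presented by van Oosten \cite{vO}. The rest of the interpretation follows McCarty
\cite{McC}. Negative sentences then take no notice of the strong model, while a
set which is characterized \emph{uniquely} has its rank bounded by that model.

\section{Theories}

We fix the theories to be compared and the sentences on which they are compared.
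The words \emph{proposition} and \emph{set} have in type theory the meaning of
\cite{HoTT}.

\begin{definition}
The theory $\T$ is intensional Martin-L\"of type theory with dependent sums and
products, disjoint sums, identity types, finite types, natural numbers $\Nat$,
W-types and cumulative universes $\U_0,\U_1,\ldots$ closed under these, together
with
\begin{itemize}
\item function extensionality and effective quotients of sets;
\item a set $\Omega:\U_0$, with a family of propositions $\mathrm{El}(p):\U_0$
for $p:\Omega$, such that every proposition in any universe is equivalent to
$\mathrm{El}(p)$ for a unique $p$.
\end{itemize}
The theory $\Tset$ is $\T$ with uniqueness of identity proofs, and $\Tun$ is $\T$
with the univalence axiom.
\end{definition}

We identify propositions with elements of $\Omega$. Existential quantifiers and
disjunctions are propositional, and unique choice is provable in $\T$. So $\Tset$
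is a language for a topos with universes, and $\Tun$ is univalent type theory
with propositional resizing.

\begin{definition}
The intuitionistic theory $\IZR$ has the axioms of Extensionality, Pairing,
Union, Power Set and Infinity, and the schemes of Separation, $\in$-induction and
Replacement
\[
\forall x\in a\ \exists!y\ \varphi(x,y)\to
\exists b\ \forall x\in a\ \exists y\in b\ \varphi(x,y).
\]
A \dfn{universe} is a transitive set $U$ which contains $\omega$ and, for
$a,b\in U$, contains $\{a,b\}$, $\bigcup a$, the power set of $a$ and the range
of every function $a\to U$. The theory $\IZU$ adds to $\IZR$ constants for
universes $U_0\in U_1\in\cdots$.
\end{definition}

Collection is the scheme with $\exists y$ in place of $\exists!y$. We write
$\Zer$ for classical Zermelo set theory.

\begin{definition}
An \dfn{analytical formula} is a formula of second order arithmetic, built from
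$x=y$, $x+y=z$, $x\cdot y=z$ and $x\in X$ by $\bot$, $\wedge$, $\to$ and
$\forall$. The other connectives are classical abbreviations. The \dfn{negative
translation} $\varphi\nn$ is obtained by writing $\neg\neg$ before each atomic
formula of $\varphi$.
\end{definition}

In type theory the two sorts are read as $\Nat$ and $\Nat\to\Omega$. In set
theory they are read as $\omega$ and its power set.

\begin{prop}\label{setmodel}
If $\Tset$ proves $\varphi\nn$, then so does $\IZU$.
\end{prop}

\begin{proof}
Use the standard interpretation of types as sets, see \cite{Acz,Bar}. The
universe $\U_n$ is $U_n$, dependent sums and products are sets of pairs and of
functions, the identity type of $a$ and $b$ is $\{0\mid a=b\}$, and a quotient is
a set of equivalence classes. The type $\Omega$ is the power set of $\{0\}$: a set
$P$ with at most one element is in bijection with $\{0\mid\exists x\ x\in P\}$.
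W-types are obtained as in any topos with natural numbers \cite{MP}, by coding
trees as sets of finite paths. Every family of types is interpreted by a function
into a universe, so Collection is never used. The two readings of $\varphi\nn$
correspond under the bijection between subsets of $\omega$ and functions from
$\omega$ to the power set of $\{0\}$.
\end{proof}

\begin{exms}\label{sentences}
The following analytical sentences will be used. A relation on numbers is called
well-founded in them if every non-empty set has a minimal element.

\noindent(a) \dfn{Borel determinacy}, $\BD$, says that every game whose payoff is
given by a well-founded Borel code is determined. It is a theorem of $\ZFC$ by
Martin \cite{Mar}. Being $\Pi^1_3$, it is a theorem of $\ZF$ by Shoenfield
absoluteness.

\noindent(b) The $\Pi^1_2$ sentence $\Rf$ says that, for every set of numbers $X$
and every well-order $\alpha$ on numbers, there is a countable $\omega$-model of
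$\Zer$ which contains $X$ and $\alpha$ and in which the cumulative hierarchy can
be iterated along $\alpha$. In $\ZFC$ one takes a countable elementary submodel
of a suitable $V_\lambda$. Hence $\Rf$ is also a theorem of $\ZF$.

\noindent(c) The $\Sigma^1_2$ sentence $\Hy$ says that there is a well-founded
model, with domain $\omega$, of $\ZFC$ with infinitely many inaccessible
cardinals. The sentence $\Hy_0$ says the same of $\ZF$.
\end{exms}

We need one theorem about determinacy. It is due to Friedman \cite{Fr71} and was
refined by Martin; see \cite{Hac} for a level by level treatment.

\begin{theorem}[Friedman]\label{friedman}
$\Zer$ proves that $\BD$ implies $\Rf$.
\end{theorem}

\section{Descent in a type theory}

The copies in $\U_0$ of a given large set are canonically isomorphic to one
another. They thus form a descent datum over the proposition that some copy
exists. The next principle asks that this datum determine a small set.

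\begin{definition}
The \dfn{descent principle} $\De$ assigns to every set $Y:\U_1$ a set $Z:\U_0$
and an injection $e:Z\to Y$, in such a way that $e$ is surjective whenever there
exists an injection of $Y$ into some set in $\U_0$.
\end{definition}

\begin{prop}\label{uad}
$\Tun$ proves $\De$.
\end{prop}

\begin{proof}
Let $P$ be the type $\sum_{Z:\U_0}(Z\simeq Y)$. If $(Z_0,e_0):P$, then $P$ is
equivalent to $\sum_{Z:\U_0}(Z\simeq Z_0)$, which is contractible by univalence.
So $P$ is a proposition, as noted in \cite{Rij}, and it is equivalent to some
$P':\U_0$. Each $w:P'$ gives a set $Z_w:\U_0$ and an equivalence $e_w:Z_w\to Y$.
Put $Z=\sum_{w:P'}Z_w$ and $e(w,z)=e_w(z)$. Then $e$ is injective, and it is
surjective if $P$ holds. If $Y$ injects into a set $X:\U_0$, its image is given
by a predicate $X\to\Omega$, so $P$ holds.
\end{proof}

\begin{remark}
The principle $\De$ does not involve higher types in an essential way. It holds
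in the interpretation of $\Tset$ in $\ZFC$ with inaccessible cardinals.
\end{remark}

\start{In the rest of this section we argue in $\T+\De$.}
A proposition $p$ is \dfn{stable} if $\neg\neg p\to p$. We write $\ec$ for
$\neg\neg\exists$, and we use classical logic freely when proving a stable
proposition.

A \dfn{graph} $g$ consists of a set $X_g:\U_0$, a relation $\prec$ on it, and a
root $r_g:X_g$. Graphs form a type $G:\U_1$. We write $g/x$ for $g$ with the root
moved to $x$. A \dfn{bisimulation} between $g$ and $h$ is a relation $B$ between
$X_g$ and $X_h$ such that
\begin{align*}
B(x,y)\wedge x'\prec x&\to\ec y'\prec y\ B(x',y'),\\
B(x,y)\wedge y'\prec y&\to\ec x'\prec x\ B(x',y').
\end{align*}
Define two stable relations on $G$ by
\begin{align*}
g\approx h\ &\text{ if }\ \ec B\ (B\text{ is a bisimulation and }B(r_g,r_h)),\\
f\eps g\ &\text{ if }\ \ec x\prec r_g\ (f\approx g/x).
\end{align*}

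\begin{lemma}\label{graphs}
\begin{enumerate}
\item The relation $\approx$ is an equivalence relation, and $\eps$ respects it
in both arguments.
\item Graphs with the same $\eps$-members are related by $\approx$.
\item For every family of graphs $(g_i)$ indexed by a set in $\U_0$ there is a
graph $\sup_i g_i$ such that $f\eps\sup_i g_i$ if and only if
$\ec i\ (f\approx g_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Identities, converses and composites of bisimulations are bisimulations. If
$B$ witnesses $g\approx h$ and $x\prec r_g$, there is classically $y\prec r_h$
with $B(x,y)$, and $B$ witnesses $g/x\approx h/y$. So $g$ and $h$ have the same
members.

(ii) By (i), the relation $g/x\approx h/y$ is a bisimulation. If $g$ and $h$ have
the same members, it remains one when the pair of roots is added.

(iii) Take the disjoint union of the $g_i$ and add a new root, whose predecessors
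are the old roots. Each inclusion is a bisimulation.
\end{proof}

Descent provides a representative of a bisimulation class without a choice of an
element in it.

\begin{lemma}\label{canon}
Let $S$ be a predicate on $G$ such that $S(g)$ and $S(h)$ imply $g\approx h$. One
can construct from $S$ a graph $c(S)$ such that $S(g)$ implies $g\approx c(S)$.
\end{lemma}

\begin{proof}
Let $[g]:G\to\Omega$ be the predicate of being $\approx$-related to $g$, so that
$[g]=[h]$ if and only if $g\approx h$. For predicates $C,C'$ on $G$ write
$C\lhd C'$ for $\ec f,h\ (C(f)\wedge C'(h)\wedge f\eps h)$. Thus $[f]\lhd[h]$ if
and only if $f\eps h$.

Let $Y:\U_1$ be the set of those predicates $C$ on $G$ with stable values such
that
\[
\forall g\ \bigl(S(g)\to\ec x:X_g\ (C=[g/x])\bigr).
\]
Equality in $Y$ is stable. Take $e:Z\to Y$ from $\De$. Define $z'\prec z$ by
$e(z')\lhd e(z)$, write $Z/z$ for the resulting graph with root $z$, and put
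\[
c(S)=\sup_{z:\ e(z)\lhd S}Z/z.
\]

Now suppose $S(g)$. Send $C:Y$ to the predicate $x\mapsto C(g/x)$ on $X_g$. This
map is injective. Indeed, suppose $C$ and $C'$ have the same image. We may assume
$C=[g/x]$ and $C'=[g/x']$; then $C'(g/x)$ holds, so $C=C'$. It follows from $\De$
that $e$ is surjective.

We check that the relation $e(z)=[g/x]$ is a bisimulation. Suppose it holds of
$z$ and $x$. If $z'\prec z$, we may assume $e(z')=[f]$. Then $f\eps g/x$, so
classically $e(z')=[g/x']$ for some $x'\prec x$. If instead $x'\prec x$, then
$[g/x']$ is in $Y$. For, given $h$ with $S(h)$, we may assume $e(z)=[h/y]$; then
$g/x'\eps h/y$, and classically $[g/x']=[h/y']$ for some $y'$. Hence
$[g/x']=e(z')$ for some $z'$, and $z'\prec z$.

Finally $[g]$ is in $Y$, say $[g]=e(z_0)$, and so $g\approx Z/z_0$. Since
$e(z)\lhd S$ is equivalent to $z\prec z_0$, the graphs $Z/z_0$ and $c(S)$ have the
same members. Apply \ref{graphs}(ii).
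\end{proof}

\begin{theorem}\label{lower}
If $\ZF$ proves an analytical sentence $\varphi$, then $\T+\De$, and hence
$\Tun$, proves $\varphi\nn$.
\end{theorem}

\begin{proof}
Relativizing to the well-founded sets, we may assume that the proof of $\varphi$
does not use Foundation. Interpret sets as graphs, equality as $\approx$,
membership as $\eps$, and $\exists$ and $\vee$ by their double negations. All
formulas become stable and respect $\approx$, so classical logic is valid.

Extensionality is \ref{graphs}(ii). Pairs are suprema of two graphs. The union of
$g$ is the supremum of the $g/x'$ over all $x'\prec x\prec r_g$. For a predicate
$A$ on $X_g$, let $g_A$ be the supremum of the $g/x$ with $x\prec r_g$ and $A(x)$.
Separation for $\psi$ is given by $g_A$ where $A(x)$ is $\psi(g/x)$. The power set
of $g$ is $\sup_A g_A$, because a subset $h$ of $g$ has the same members as $g_A$
where $A(x)$ is $g/x\eps h$.

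For Replacement, suppose $\psi$ is functional on the members of $g$. For
$x\prec r_g$ the predicate $S_x=\psi(g/x,-)$ satisfies the hypothesis of
\ref{canon}. So every value of $\psi$ on a member of $g$ is a member of
$\sup_x c(S_x)$.

Put $\num n=\sup_{m<n}\num m$ and $\num\omega=\sup_n\num n$. Induction on $\Nat$
shows that $\num m\approx\num n$ only if $m=n$, that $\num\omega$ is the least
inductive set, and that the set-theoretic sum and product of numerals are the
expected numerals. This gives Infinity. For a predicate $X$ on $\Nat$, the graph
$\sup_{n:X(n)}\num n$ has $\num n$ as a member if and only if $\neg\neg X(n)$,
and every subset of $\num\omega$ is $\approx$-related to a graph of this form. By
induction on formulas, the interpretation of $\varphi$ is therefore equivalent to
$\varphi\nn$.
\end{proof}

\section{Realizability in two stages}

We turn to the upper bound. The arguments of this section and the next are
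carried out in $\Zer$.

\start{Fix a transitive model $M$ of $\ZF$, of height $\theta$, such that
$V_{\theta+\theta}$ exists.}
As usual for modified realizability, choose a bijective pairing of numbers with
$\pr{0,0}=0$, and a numbering of the partial recursive functions with $0\cdot k=0$
for all $k$. The components of $e$ are $(e)_0$ and $(e)_1$. A statement about
$e\cdot k$ includes the assertion that it is defined.

\begin{definition}
A \dfn{label} is an element $p$ of $M$ which is a set of pairs $(k,q)$, with
$k\in\omega$ and $q$ a label. These pairs are its \dfn{entries}, and its
\dfn{rank} $\rk p$ is the supremum of the ordinals $\rk q+1$.

A \dfn{name} is a pair $a=(|a|,A)$, where $|a|$ is a label and $A$ is a set of
pairs $(k,b)$ such that $b$ is a name and $(k,|b|)\in|a|$. The entries of $a$ are
the elements of $A$, and $\rk a=\rk|a|$.

The \dfn{objects of stage $0$} are the labels, and the \dfn{objects of stage $1$}
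are the names. For an object $a$ of stage $i$ and $j\le i$, we write $a^j$ for $a$
if $j=i$, and for $|a|$ otherwise.
\end{definition}

\begin{remark}\label{small}
The set $A$ need not belong to $M$. Nevertheless, by induction, a name of rank
$\xi$ has set-theoretic rank at most $\theta+5\cdot(\xi+1)$. So the names form a
subset of $V_{\theta+\theta}$, and all the recursions below are available in
$\Zer$. Every label $p$ is the label of a name, namely $(p,\emptyset)$.
\end{remark}

\begin{definition}\label{real}
For a formula $\varphi$ with parameters of stage $i$, let $\varphi^j$ be the
result of replacing each parameter $a$ by $a^j$. The relation $e\Vdash_i\varphi$
is defined as follows.
\begin{itemize}
\item $e\Vdash_i a\in b$ if $e=\pr{k+1,u}$ and $u\Vdash_i a=c$ for some entry
$(k,c)$ of $b$, or if $i=0$ and $e=0$.
\item $e\Vdash_i a=b$ if, for all $j\le i$, we have $(e)_0\cdot k\Vdash_j c\in b^j$
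for every entry $(k,c)$ of $a^j$, and $(e)_1\cdot k\Vdash_j c\in a^j$ for every
entry $(k,c)$ of $b^j$.
\item $e\Vdash_i\bot$ if $i=0$ and $e=0$.
\item $e\Vdash_i\varphi\wedge\psi$ if $(e)_0\Vdash_i\varphi$ and
$(e)_1\Vdash_i\psi$.
\item $e\Vdash_i\varphi\vee\psi$ if $e=\pr{0,r}$ with $r\Vdash_i\varphi$, or
$e=\pr{1,r}$ with $r\Vdash_i\psi$.
\item $e\Vdash_i\varphi\to\psi$ if $e\cdot r\Vdash_j\psi^j$ whenever $j\le i$ and
$r\Vdash_j\varphi^j$.
\item $e\Vdash_i\forall x\,\varphi(x)$ if $e\Vdash_i\varphi(a)$ for all objects $a$
of stage $i$.
\item $e\Vdash_i\exists x\,\varphi(x)$ if $e\Vdash_i\varphi(a)$ for some object $a$
of stage $i$.
\end{itemize}
A formula is \dfn{valid} if its universal closure has a realizer at stage $1$.
\end{definition}

The atomic clauses are a recursion on rank. For each fixed formula, the relation
$\Vdash_0$ is definable in $M$, because it refers only to numbers and labels. One
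may think of $0$ as an error, which is tolerated at stage $0$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $e\Vdash_1\varphi$, then $e\Vdash_0\varphi^0$.
\item At stage $0$, the number $0$ realizes every formula.
\item At stage $1$, the formula $\neg\varphi$ has a realizer if and only if
$\varphi$ has none, and in that case $0$ realizes it.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) and (ii) are inductions on $\varphi$. For $\forall$ in (i), use that every
label is the label of a name. For (ii), use $\pr{0,0}=0$ and $0\cdot k=0$.

(iii) Nothing realizes $\bot$ at stage $1$, so $\varphi$ and $\neg\varphi$ cannot
both have realizers there. If $\varphi$ has none, only the case $j=0$ of the
clause for implication has to be checked, and $0\cdot r=0$ realizes $\bot$ there.
\end{proof}

We adopt two conventions. First, \emph{an algorithm that inspects a realizer of a
membership statement returns $0$ if that realizer is $0$.} This case arises only
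at stage $0$, where the answer is correct by \ref{basic}(ii). So we describe
algorithms only on inputs $\pr{k+1,u}$. Second, we define an object by one
description of its entries. Read at stage $0$ it gives a label, and read at stage
$1$ it gives a name over that label. When the stage is omitted, an argument
applies to both.

\begin{lemma}\label{logic}
The valid formulas are closed under intuitionistic predicate logic with equality.
\end{lemma}

\begin{proof}
By \ref{basic}(i), the usual combinators of Kleene realizability work for the
connectives and the quantifiers. The formula $\bot\to\varphi$ is realized by $0$.

By the recursion theorem there is $\mathbf r=\pr{f,f}$ with
$f\cdot k=\pr{k+1,\mathbf r}$. It realizes $a=a$, by induction on rank. If $u$
realizes $a=b$, then $\bar u=\pr{(u)_1,(u)_0}$ realizes $b=a$. Define
simultaneously
\begin{align*}
\tau(e,f)&=\pr{\lambda k.\,\mu((e)_0\cdot k,f),\ \lambda k.\,\mu((f)_1\cdot k,\bar e)},\\
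\mu(\pr{k+1,u},f)&=\nu(u,(f)_0\cdot k),\\
\nu(u,\pr{k+1,v})&=\pr{k+1,\tau(u,v)}.
\end{align*}
We claim that $\tau$ takes realizers of $a=b$ and $b=c$ to one of $a=c$, that
$\mu$ takes realizers of $a\in b$ and $b=c$ to one of $a\in c$, and that $\nu$
takes realizers of $a=b$ and $b\in c$ to one of $a\in c$. Argue by induction on
the rank of $b$. The claim for $\mu$ follows from the claim for $\nu$ at the
entries of $b$. It implies the claim for $\tau$ at $b$, which implies the claim
for $\nu$ at $b$.
\end{proof}

In particular, each formula $\varphi(x)$ has a partial recursive function
$\sigma_\varphi$ such that $\sigma_\varphi(u,r)$ realizes $\varphi(b)$ when $u$
realizes $a=b$ and $r$ realizes $\varphi(a)$.

\begin{remark}\label{entries}
If $(k,b)$ is an entry of $a$, then $\hat k=\pr{k+1,\mathbf r}$ realizes $b\in a$.
Conversely, suppose that $f\cdot k\Vdash_j\varphi^j(b)$ for all $j\le i$ and all
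entries $(k,b)$ of $a^j$. Then
$\pr{k+1,u}\mapsto\sigma_\varphi(\bar u,f\cdot k)$ realizes
$\forall x\in a\ \varphi(x)$ at stage $i$. So a bounded universal statement can be
checked on entries.
\end{remark}

For $0<\xi<\theta$, let $W_\xi$ be the object whose entries are the pairs $(0,b)$
with $\rk b<\xi$. The labels of rank less than $\xi$ form a set in $M$, so this is
legitimate, and $\rk W_\xi\le\xi$.

\begin{lemma}\label{levels}
The following hold, with realizers and conversions that do not depend on $\xi$ or
on the objects involved.
\begin{enumerate}
\item If $\rk b<\xi$, then $b\in W_\xi$ is realized.
\item If $\rk a\le\xi$, then $a\subseteq W_\xi$ is realized. So is the
transitivity of $W_\xi$.
\item If $\rk a\le\xi$, then $\forall y\,(y\subseteq a\to y\in W_{\xi+1})$ is
realized.
\item Realizers of $\forall x\in W_\xi\ \varphi(x)$ can be converted recursively to
and from numbers that realize $\varphi(b)$ for all $b$ of rank less than $\xi$.
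The same holds with $\exists$ and ``for some $b$''.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use $\hat0$.

(ii) Use $\pr{k+1,u}\mapsto\pr{1,u}$. Transitivity follows by \ref{entries}.

(iii) Let $e$ realize $y\subseteq a$. Let $y^*$ have as entries the pairs $(r,b)$
such that $\rk b<\xi$ and $r$ realizes $b\in y$. Its rank is at most $\xi$. For an
entry $(r,b)$ of $y^*$, the number $r$ itself realizes $b\in y$. For an entry
$(k,c)$ of $y$, write $e\cdot\hat k=\pr{l+1,u}$. Then $u$ realizes $c=b$ for some
$b$ of rank less than $\xi$. So $r=\pr{k+1,\bar u}$ realizes $b\in y$, and
$\pr{r+1,u}$ realizes $c\in y^*$. We have computed from $e$ a realizer $v$ of
$y=y^*$, and $\pr{1,v}$ realizes $y\in W_{\xi+1}$.

(iv) The universal case is \ref{entries}. In the existential case send $r$ to
$\pr{\hat0,r}$, and $\pr{\pr{1,u},r}$ to $\sigma_\varphi(u,r)$. If an error
occurs, the output $0$ realizes $\varphi(\emptyset)$ at stage $0$.
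\end{proof}

Let $\num n$ be the object with entries $(m,\num m)$ for $m<n$. Let $\num\omega$
be the object with entries $(n,\num n)$ for all $n$.

\begin{prop}\label{axioms}
All axioms of $\IZR$ other than Replacement are valid, and $\num\omega$ is
realized to be the least inductive set.
\end{prop}

\begin{proof}
\emph{Extensionality.} If $e$ realizes $a\subseteq b$ and $f$ realizes
$b\subseteq a$, then $\pr{\lambda k.\,e\cdot\hat k,\lambda k.\,f\cdot\hat k}$
realizes $a=b$.

\emph{Separation.} Given $a$ and $\varphi$, let $b$ have as entries the pairs
$(\pr{k,r},c)$ such that $(k,c)$ is an entry of $a$ and $r$ realizes $\varphi(c)$.
The label exists by Separation in $M$, and the name lies over it by
\ref{basic}(i). The equivalence of $x\in b$ with $x\in a\wedge\varphi(x)$ is
realized by the two maps
\begin{align*}
\pr{\pr{k,r}+1,u}&\mapsto\pr{\pr{k+1,u},\sigma_\varphi(\bar u,r)},\\
\pr{\pr{k+1,u},r}&\mapsto\pr{\pr{k,\sigma_\varphi(u,r)}+1,u}.
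\end{align*}

\emph{Pairing, Union and Power Set.} By \ref{levels}(i)--(iii), a suitable $W_\xi$
contains all elements of the required set. Apply Separation.

\emph{$\in$-induction.} Let $e$ realize
$\forall x\,(\forall y\in x\ \varphi(y)\to\varphi(x))$. By the recursion theorem,
compute from $e$ an index $g$ with
$g\cdot\pr{k+1,u}\simeq\sigma_\varphi(\bar u,e\cdot g)$. By induction on the rank
of $a$, the number $g$ realizes $\forall y\in a\ \varphi(y)$, and hence $e\cdot g$
realizes $\varphi(a)$.

\emph{Infinity.} The number $0$ realizes that $\num0$ is empty. The equivalence of
$x\in\num{n+1}$ with $x\in\num n\vee x=\num n$ is realized recursively in $n$:
send $\pr{k+1,u}$ to $\pr{0,\pr{k+1,u}}$ if $k<n$ and to $\pr{1,u}$ if $k=n$, and
reverse these assignments for the converse. By \ref{entries}, $\num\omega$ is
realized to be inductive. From a realizer that $b$ is inductive one computes, by
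recursion on $n$, realizers of $\num n\in b$. This gives $\num\omega\subseteq b$,
again by \ref{entries}.
\end{proof}

\section{Replacement by trimming}

Collection in $M$ bounds the ranks of some witnesses at stage $0$, but a witness
at stage $1$ may lie over a label beyond that bound. Uniqueness makes this label
equal to one within the bound, except where the realizer of the equality reports
an error. The entries at which it does so can be discarded.

\begin{definition}
For an object $a$ and a number $u$, the \dfn{trimming} $\tr(a,u)$ is defined by
recursion on rank. Its entries are the pairs $(k,\tr(b,v))$ such that $(k,b)$ is
an entry of $a$ and $(u)_0\cdot k=\pr{l+1,v}$ for some $l$.
\end{definition}

On labels this recursion takes place in $M$. For a name $a$ we have
$|\tr(a,u)|=\tr(|a|,u)$.

\begin{lemma}\label{trim}
\begin{enumerate}
\item If $u\Vdash_0p=p'$, then $\rk\tr(p,u)\le\rk p'$.
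\item There is a recursive function $\rho$ such that $u\Vdash_i a=a'$ implies
$\rho(u)\Vdash_i a=\tr(a,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use induction on the rank of $p$. Let $(k,\tr(q,v))$ be an entry of
$\tr(p,u)$, coming from an entry $(k,q)$ of $p$. The number
$(u)_0\cdot k=\pr{l+1,v}$ realizes $q\in p'$ and is not $0$. So $v\Vdash_0q=q'$
for some entry $(l,q')$ of $p'$, and $\rk\tr(q,v)\le\rk q'<\rk p'$.

(ii) By the recursion theorem let $\rho(u)=\pr{f,g}$, where $f$ and $g$ first
compute $(u)_0\cdot k$. If the result is $0$, they return $0$. If it is
$\pr{l+1,v}$, then
\[
f\cdot k=\pr{k+1,\rho(v)},\qquad g\cdot k=\pr{k+1,\overline{\rho(v)}}.
\]
Use induction on the rank of $a$. Let $j\le i$ and let $(k,b)$ be an entry of
$a^j$, so that $(u)_0\cdot k\Vdash_j b\in a'^j$. If this number is $0$, then
$j=0$, the answer $f\cdot k=0$ is correct, and $(k,b)$ contributes no entry to the
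trimming. Otherwise $v\Vdash_j b=b'$ for some $b'$. Then
$\rho(v)\Vdash_j b=\tr(b,v)$, and $(k,\tr(b,v))$ is an entry of $\tr(a^j,u)$. Hence
\[
f\cdot k\Vdash_j b\in\tr(a^j,u),\qquad g\cdot k\Vdash_j\tr(b,v)\in a^j.
\]
Every entry of $\tr(a^j,u)$ arises in this way.
\end{proof}

\begin{prop}\label{repl}
Replacement is valid.
\end{prop}

\begin{proof}
Suppose that $e$ realizes at stage $i$ the formula
\[
\forall x\in a\ \exists y\ \bigl(\varphi(x,y)\wedge\forall z\,(\varphi(x,z)\to y=z)\bigr).
\]
For every $k$ that occurs in an entry of $a^0$, write
$e\cdot\hat k=\pr{r_k,h_k}$ and $u_k=h_k\cdot r_k$. For each entry $(k,p)$ of
$a^0$ there is a label $q$ with $r_k\Vdash_0\varphi^0(p,q)$. By Collection in $M$
there is $0<\xi<\theta$ such that $q$ can always be found of rank less than $\xi$.

Let $j\le i$ and let $(k,b)$ be an entry of $a^j$. There is an object $c$ of stage
$j$ with
\[
r_k\Vdash_j\varphi^j(b,c),\qquad
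h_k\Vdash_j\forall z\,(\varphi^j(b,z)\to c=z).
\]
Take also a label $q$ of rank less than $\xi$ with $r_k\Vdash_0\varphi^0(b^0,q)$.
Instantiating $z$ with $c$ at stage $j$, and with $q$ at stage $0$, we find that
the \emph{same} number $u_k$ satisfies
\[
u_k\Vdash_j c=c,\qquad u_k\Vdash_0c^0=q.
\]
Put $c^*=\tr(c,u_k)$. The second fact and \ref{trim}(i) give $\rk c^*<\xi$. The
first fact and \ref{trim}(ii) give $\rho(u_k)\Vdash_j c=c^*$. Therefore
\[
\pr{\hat0,\sigma_\varphi(\rho(u_k),r_k)}\Vdash_j
c^*\in W_\xi\wedge\varphi^j(b,c^*),
\]
where $\sigma_\varphi$ substitutes in the second variable. This number is computed
from $e$ and $k$ alone. By \ref{entries} we obtain from $e$ a realizer of
$\forall x\in a\ \exists y\in W_\xi\ \varphi(x,y)$, and hence of the conclusion.
\end{proof}

\begin{prop}\label{univ}
If $M$ satisfies $\ZFC$ and $\kappa$ is inaccessible in $M$, then $W_\kappa$ is
realized to be a universe.
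\end{prop}

\begin{proof}
By \ref{levels}, $W_\kappa$ is transitive and contains $\num\omega$, and
quantifiers bounded by $W_\kappa$ may be taken to range over the objects of rank
less than $\kappa$. For $\eta<\kappa$, every subset of $W_\eta$ belongs to
$W_{\eta+1}$, hence to $W_\kappa$. If $a$ and $b$ have rank less than
$\xi<\kappa$, then $\{a,b\}$, $\bigcup a$ and the power set of $a$ are subsets of
$W_{\xi+1}$. All the realizers involved are independent of $\xi$ and $\eta$.

Now let $\rk a<\kappa$, and suppose it is realized that $f$ is a function from $a$
to $W_\kappa$. Apply the proof of \ref{repl} to the formula $(x,y)\in f$. By
\ref{levels}(iv) we can first convert the given realizer, so that all witnesses
have rank less than $\kappa$. The label $a^0$ has cardinality less than $\kappa$
in $M$, so the bound $\xi$ can be chosen below $\kappa$. The range of $f$ is then
realized to be a subset of $W_\xi$, and hence an element of $W_\kappa$.
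\end{proof}

It remains to see that negative sentences are independent of $M$. Say that a
sentence with names as parameters \dfn{holds} if it has a realizer at stage $1$.
The sentences that hold are closed under deduction in $\IZR$.

\begin{lemma}\label{negative}
An analytical sentence $\varphi$ is true if and only if $\varphi\nn$ holds.
\end{lemma}

\begin{proof}
By \ref{axioms} we may read $\omega$ as $\num\omega$. If $\num m=\num n$ holds,
then every $\num k$ with $k<m$ is equal to some $\num l$ with $l<n$, and
conversely. So $m=n$, by induction. The recursion equations show that true
instances of the graphs of sum and product hold on numerals. Since these graphs
are provably functional, false instances do not hold.

Assign to each number variable a name $a$ such that $a=\num n$ holds for some $n$,
and call this unique $n$ its value. Assign to each set variable a name $b$, with
value $\{n\mid\num n\in b\text{ holds}\}$. We show by induction on $\varphi$ that
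if $\varphi$ is true of the values, then $0\Vdash_1\varphi\nn$, and that if
$\varphi\nn$ holds, then $\varphi$ is true of the values.

For atomic formulas this follows from the first paragraph and \ref{basic}(iii).
The cases of $\bot$ and $\wedge$ are immediate. Suppose $\varphi\to\psi$ is true.
If $r\Vdash_1\varphi\nn$, then $\varphi$ and $\psi$ are true, so $0\cdot r=0$
realizes $\psi\nn$. At stage $0$ use \ref{basic}(ii). Conversely, if $e$ realizes
the implication and $\varphi$ is true, then $e\cdot0$ realizes $\psi\nn$, so $\psi$
is true.

The quantifiers are treated like implication, using two facts. First,
$a\in\num\omega$ holds if and only if $a$ has a numerical value. Second, every set
$X\subseteq\omega$ is the value of a name $b$ for which $b\subseteq\num\omega$
holds: take the label of $\num\omega$, with the entries $(n,\num n)$ for $n\in X$.
\end{proof}

We collect what has been shown.

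\begin{theorem}[in $\Zer$]\label{model}
Let $M$ be a transitive model of $\ZF$ of height $\theta$, and suppose that
$V_{\theta+\theta}$ exists. Then $\IZR$ is consistent with the negative
translations of all true analytical sentences. If $M$ satisfies $\ZFC$ and has
infinitely many inaccessible cardinals, the same holds for $\IZU$ and for
$\Tset$.
\end{theorem}

\begin{proof}
By \ref{logic}, \ref{axioms}, \ref{repl} and \ref{negative}, all consequences of
the first theory are valid, and $\bot$ is not. For $\IZU$, interpret $U_n$ as
$W_{\kappa_n}$, where $\kappa_0<\kappa_1<\cdots$ are inaccessible in $M$, and use
\ref{univ} and \ref{levels}(i). For $\Tset$, apply \ref{setmodel} to the negation
of a finite conjunction of true sentences.
\end{proof}

\section{Applications to classical analysis}

Let $\Sy$ be $\Zer$ with the following axiom: there is a well-founded model, with
domain $\omega$, of $\ZFC$ with infinitely many inaccessible cardinals, and the
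cumulative hierarchy can be iterated along two consecutive copies of its
ordinals. It is a subtheory of $\ZF+\Hy$.

\begin{prop}\label{upper}
Let $\varphi$ be an analytical sentence. If $\Tset$ or $\IZU$ proves
$\varphi\nn$, then $\Sy$ proves $\varphi$.
\end{prop}

\begin{proof}
Argue in $\Sy$. The given model can be collapsed, inside the given hierarchy, to a
transitive set $M$ as in \ref{model}. If $\varphi$ were false, the theory in
question would be consistent with $(\neg\varphi)\nn$, which is $\neg(\varphi\nn)$.
The given proof of $\varphi\nn$ excludes this.
\end{proof}

\begin{lemma}\label{godel}
If $\Sy$ is consistent, it proves neither $\Rf$ nor $\BD$.
\end{lemma}

\begin{proof}
Argue in $\Sy+\Rf$. Let $X$ code the model in the axiom of $\Sy$, and let $\alpha$
consist of two copies of its ordinals. Take an $\omega$-model $K$ as in $\Rf$.
Well-foundedness passes down to $K$, and satisfaction in a structure with domain
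$\omega$ is absolute for $K$. So $K$ is a model of $\Sy$. Thus $\Sy+\Rf$ proves
$\Con(\Sy)$. Apply G\"odel's second incompleteness theorem and \ref{friedman}.
\end{proof}

\begin{theorem}\label{main}
Suppose that $\ZF+\Hy$ is consistent.
\begin{enumerate}
\item The sentences $\BD\nn$ and $\Rf\nn$ are provable in $\Tun$, and already in
$\T+\De$. They are not provable in $\Tset$, nor in $\IZU$.
\item The $\Pi^0_1$ sentence $\Con(\Tset+\Hy\nn)$ is provable in $\Tun+\Hy\nn$, and
already in $\T+\De+\Hy\nn$. It is not provable in $\Tset+\Hy\nn$.
\end{enumerate}
In particular, univalence is not conservative over $\T$ for negative sentences of
second order arithmetic.
\end{theorem}

\begin{proof}
(i) Provability follows from \ref{sentences} and \ref{lower}. Unprovability
follows from \ref{upper} and \ref{godel}.

(ii) In $\ZF+\Hy$ the hypotheses of \ref{model} are satisfied and $\Hy$ is a true
analytical sentence. So $\ZF$ proves the analytical sentence
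$\Hy\to\Con(\Tset+\Hy\nn)$. Apply \ref{lower}, and note that a $\Pi^0_1$ sentence
is equivalent in $\T$ to its negative translation. A $\Pi^0_1$ theorem of the
consistent theory $\ZF+\Hy$ is true, so $\Tset+\Hy\nn$ is consistent. By G\"odel's
theorem it does not prove its own consistency.
\end{proof}

\begin{remark}
The theorem does not hold for a trivial reason. Under $\Hy$ the theory $\Tun$ is
consistent, by the simplicial model \cite{KL}. Note also that the proof of
\ref{lower} uses only two universes, while the upper bound allows all of them.
\end{remark}

\section{Examples from constructive foundations}

\subsection{Two-level foundations over the Calculus of Constructions}
Call a theory \dfn{set-level} if every sentence $\varphi\nn$ that it proves is
provable in $\IZU$. This is the case for any type theory that is sound for the
interpretation in \ref{setmodel}. Barras \cite{Bar} develops that interpretation
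for the Calculus of Constructions with universes and inductive families, and it
also validates extensionality of functions and of propositions, quotients and
unique choice. Call an interpretation of one theory in another \dfn{absolute} if
every sentence $\varphi\nn$ is provably equivalent to its interpretation.

\begin{cor}\label{nointerp}
If $\ZF+\Hy$ is consistent, neither $\Tun$ nor $\T+\De$ has an absolute
interpretation in a set-level theory.
\end{cor}

\begin{proof}
Otherwise $\IZU$ would prove $\BD\nn$, contrary to \ref{main}(i).
\end{proof}

The embedding of a doctrine in its elementary quotient completion is the identity
on fibres and preserves conjunction, implication and universal quantification
\cite[Sections 5 and 6]{MR}. So, when numbers and predicates on numbers are taken
from the intensional level, the resulting interpretation is absolute. The
corollary says that no choice of universes in such a quotient model, over a
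set-level intensional theory, can validate $\T+\De$. Descent for predicates comes
with the completion, and descent for small families cannot be added to it. In the
same way, a cubical or simplicial construction carried out in $\IZU$ cannot
validate univalence together with resizing if it is absolute.

\subsection{Intuitionistic set theory}
Without universes, the hypothesis $\Hy_0$ is enough.

\begin{cor}\label{izf}
The theory $\ZF+\Hy_0$ proves the consistency of $\IZR+\Hy_0\nn$. If $\ZF+\Hy_0$
is consistent, then $\IZR$ does not prove $\BD\nn$.
\end{cor}

\begin{proof}
The first assertion is an instance of the first part of \ref{model}. For the
second, repeat \ref{upper} and \ref{godel} with a well-founded model of $\ZF$ in
the axiom of $\Sy$.
\end{proof}

With Collection in place of Replacement, Friedman's interpretation \cite{Fr73}
gives $\varphi\nn$ for every analytical theorem $\varphi$ of $\ZF$. So Collection
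raises the consistency strength of $\IZR+\Hy_0\nn$. Classically, Borel determinacy
is the standard example of a theorem that needs Replacement. Intuitionistically,
Replacement does not suffice for its negative translation.

\section{Conclusions and future work}

Quotients, extensionality, unique choice and any number of universes leave the
classical analysis available in impredicative type theory within the theory
$\Sy$. Univalence for a single universe yields all the classical analysis of
$\ZF$, and it does so through the descent of families of sets. This marks a limit
to what a quotient completion can supply to the extensional level of a
foundation.

The separation in consistency strength is relative to $\Hy$, and we have not
removed that hypothesis. It is needed because the labels must satisfy Collection
and must be well-founded, the latter to keep the names inside
$V_{\theta+\theta}$. Whether $\Tun$ and $\Tset$ prove the same arithmetical
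sentences is left open, as is the original conjecture of \cite{FS}. It would also
be useful to know which further principles can be added to $\Tset$ without losing
the upper bound. Markov's principle and dependent choice are the first
candidates.

\end{document}
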